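\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\no{\mathbf{No}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\J{\mathbb{J}}
\newcommand\T{\mathbb{T}}
\newcommand\M{\mathfrak{M}}
\newcommand\Nf{\mathfrak{N}}
\newcommand\G{\mathfrak{G}}
\newcommand\m{\mathfrak{m}}
\newcommand\n{\mathfrak{n}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fr{\mathfrak{r}}
\newcommand\cO{\mathcal{O}}
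\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\Tae{T_{\mathrm{an,exp}}}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\res{res}

\title{Surreal numbers, transseries and o-minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A transseries defines, by substitution, a function on the positive
infinite surreal numbers. Berarducci and Mantova suggested that such
functions, restricted to half-lines, might generate an o-minimal
structure. We prove this for all logarithmic-exponential transseries,
with no assumption of convergence or finite generation. For the
unrestricted functions we obtain weak o-minimality, and quantifier
elimination in a language of series in several variables. The main
step is an identity theorem for compositions of transseries with
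arbitrary surreal parameters.
\end{abstract}

\maketitle

\section{Introduction}

Transseries are formal expansions of functions that do not oscillate
at infinity. They are central to \'Ecalle's work on Dulac's problem
\cite{Ec}, and their standard version is the field $\T$ of
logarithmic-exponential series \cite{DMM97,DMM01}. In \cite{BM18},
Berarducci and Mantova proved that Conway's field $\no$ of surreal
numbers \cite{Co} is itself a field of transseries in a wider sense,
and equipped it with a derivation. Their motivation was van der
Hoeven's expectation that numbers and growth rates of functions should
correspond to each other. Aschenbrenner, van den Dries and van der
Hoeven then showed that $\no$ is an elementary extension of $\T$ as a
differential field \cite{ADH17,ADH19}.

These results regard a transseries as an element of a field. It can
also be regarded as a function: by \cite{BM19}, one can substitute any
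surreal number $x>\R$ in any $f\in\T$, and even in any element of the
larger field of omega-series. The introduction of \cite{BM19} raises
the conjecture that the exponential field $\no$, expanded by these
functions, has a good model theory, and suggests that their
restrictions to half-lines may form an o-minimal structure. So far the
results in this direction concern one function at a time. Each
function $x\mapsto f(x)$ is monotone, by Edgar \cite{Ed} and Mantova
\cite{Ma}, and has the intermediate value property. The mean value
property is listed as open in \cite{Ma}, also for $f\in\T$.

We prove the conjecture for $\T$.

\begin{thmA}[\ref{thm:omin}]
The ordered exponential field $\no$, expanded by the restricted
analytic functions and by all the functions
\[
[a,+\infty)\to\no,\quad x\mapsto f(x)\qquad(f\in\T,\ a>\R),
\]
is o-minimal. So is the analogous expansion of $\T$, with $a\in\T$.
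\end{thmA}

Some restriction is needed, because the class of positive infinite
numbers has no infimum. To describe the unrestricted functions, we use
series in several variables
\[
\sum c_{m}(z_1,\dots,z_p)\,m_1(x_1)\cdots m_s(x_s),
\]
where each $m_l$ ranges in a reverse well-ordered set of transmonomials
of bounded height and each $c_m$ is real analytic on $[-1,1]^p$
(Definition~\ref{def:series}). Let $\cL$ be the language of ordered
rings with symbols for $\exp$, $\log$, these series, and the ring of
finite numbers.

\begin{thmB}[\ref{thm:qe}, \ref{cor:elementary}]
The $\cL$-theory of $\no$ is weakly o-minimal, and it has quantifier
elimination after naming $\omega$. Every substructure containing an
infinite number is elementary; in particular, $\T$ is an elementary
substructure. The functions $\no^{>\R}\to\no$ definable with real
parameters are exactly the transseries.
\end{thmB}

The mean value property for $\T$ follows at once. We also obtain
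uniform finiteness: for an equation in one unknown built from finitely
many transseries by composition and field operations, the number of
isolated solutions is bounded independently of the surreal parameters
(Corollary~\ref{cor:applications}). Our proof uses the fact that each
element of $\T$ has finite exponential height and logarithmic depth.
We do not settle the conjecture for arbitrary omega-series.

\medskip

The closest earlier results concern series in finitely many basic
monomials. Non-archimedean fields with formal power series on
infinitesimal boxes are o-minimal by work of Cluckers, Lipshitz and
Robinson \cite{CLR,CL}, and Cubides Kovacsics and Haskell \cite{CH}
proved weak o-minimality for separated analytic structures. Over $\R$
one has the o-minimality of restricted analytic functions with $\exp$
\cite{DMM94} and of convergent generalized power series \cite{DS}. A
transseries such as $\sum_{n\geq1}n!\,e^{-x^n}$ involves infinitely
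many independent scales. The Taylor expansion of its $n$-th term at
$x$ is valid on a radius of about $x^{1-n}$, so the terms pass from an
analytic to an exponential regime at infinitely many different places.

This is a real obstruction. Put $q=1/\omega$ and
$w_n=(-1)^nq^{n(n-1)/2}/\prod_{i=1}^n(1-q^i)$. Euler's identity
$\sum_nw_nz^n=\prod_{i\geq0}(1-zq^i)$ gives $\sum_nw_n\omega^{nj}=0$
for all $j\in\N$, as in Stieltjes' indeterminate moment problem. Hence
the function $\sum_nw_n\exp(-t\omega^n)$ on $[0,1]$ vanishes when $t$
is smaller than every $\omega^{-n}$, although it does not vanish at
$t=1$. We must show that such a function never arises by composing
transseries.

\begin{thmC}[\ref{thm:identity}]
Let $F(t)$ be a finite composition of ring operations, $\exp$, $\log$
and series as above, with arbitrary surreal parameters, defined on a
convex class $U\subseteq\no$. If $F$ vanishes on a non-trivial
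interval in $U$, then it vanishes on $U$.
\end{thmC}

\medskip

To prove Theorem C we study $F$ near each cut of a field $K$
containing the parameters. Axiom T4, established for $\no$ in
\cite{BM18}, reduces the cuts to three kinds. At a given cut we choose
a convex group $\Delta$ of monomials lying just below the top
exponential layer of one of the series in $F$, and we group the terms
of $F$ by cosets of $\Delta$. Each group is a simpler composition. The
infinitely many groups are all defined on one neighborhood of the cut,
so the identity theorem for simpler compositions makes the vanishing
groups vanish on that same neighborhood. The first remaining group
determines the sign of $F$.

For Theorems A and B we need uniformity in the parameters, so we have
to work in arbitrary models, where infinite sums are not available.
Following Mourgues and Ressayre \cite{MR,Re}, we identify such a model,
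one generator at a time, with a truncation closed subfield of $\no$.
Theorem C shows that the formal identities in this subfield hold in the
model. A splitting result (Proposition~\ref{prop:split}) then deduces
the inequalities from the identities. Its proof extends the truncation
argument of \cite{DMM97} for power series; see \cite{Fr} for
generalized power series. Our way of adjoining exponentials comes from
\cite{Re,DMM94}.

\tableofcontents

\section{Transseries as functions}

\subsection{Surreal numbers and transseries}

We write $\no=\R((\M))$, where $\M=\exp(\J)$ is the group of monomials,
$\J$ is the class of purely infinite numbers, and supports are sets;
see \cite{BM18}. A set is \textbf{well-based} if it is reverse
well-ordered. Restricted analytic functions are evaluated on $\no$ by
Taylor expansion at the standard part.

\begin{fact}[{Axiom T4, \cite[Thm.~C]{BM18}}]\label{fact:t4}
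Let $\m_i\in\M$ satisfy
$\log\m_i=\gamma_i+r_i\m_{i+1}+\delta_i$ for all $i\in\N$, where
$r_i\in\R^*$ and $\supp\gamma_i>\m_{i+1}>\supp\delta_i$. Then
$r_i=\pm1$ and $\delta_i=0$ for all large $i$.
\end{fact}

Define
\[
\G_0=\{\omega^r:r\in\R\},\quad \T_n=\R((\G_n)),\quad
\G_{n+1}=\{\omega^re^a:r\in\R,\ a\in\J\cap\T_n\}.
\]
Each $\G_n$ is a set, and a divisible convex subgroup of $\G_{n+1}$.
The field $\T_n$ is closed under the derivation $f\mapsto f'$ with
$\omega'=1$, which preserves infinite sums, and $m'/m\in\T_{n-1}$ for
$m\in\G_n$, $n\geq1$. Let $\T_{n,d}$ be defined like $\T_n$, with the
iterated logarithm $\log_d\omega$ in place of $\omega$. Then
$\exp(\T_{n,d})\subseteq\T_{n+1,d}$, and $\T$ is the directed union of
the $\T_{n,d}$. See \cite{DMM01} and \cite{ADH19,BM19}.

\begin{fact}[\cite{BM19}]\label{fact:subst}
For each surreal $x>\R$ there is a unique embedding $f\mapsto f(x)$ of
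the ordered exponential field $\T$ into $\no$ that fixes $\R$, sends
$\omega$ to $x$, and preserves summable families in each $\T_{n,d}$
and their sums.
\end{fact}

\subsection{Series in several variables}

We use \textbf{analytic} variables $z=(z_1,\dots,z_p)$, ranging in
$[-1,1]$, and \textbf{infinite} variables $x=(x_1,\dots,x_s)$, ranging
in $\no^{>\R}$. Each $x_l$ has a \textbf{height} $n_l\in\N$. For
$m\in\prod_l\G_{n_l}$ we write $m(x)=\prod_lm_l(x_l)$.

\begin{defn}\label{def:series}
A \textbf{series} is a formal sum
\[
S(z,x)=\sum_{m,\m}c_{m,\m}(z)\,m(x)\,\m
\qquad\Big(m\in\prod_l\G_{n_l},\ \m\in\M\Big)
\]
whose support is contained in a product of $s+1$ well-based sets, where
each $c_{m,\m}$ is real analytic on some neighborhood of $[-1,1]^p$.
It is \textbf{real} if only $\m=1$ occurs. A real series is
\textbf{bounded} if $m_l\leq1$ for all $l$ and all $m$ in its support.
\end{defn}

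For fixed $z\in[-1,1]^p$, the supports of all the numbers $c(z)$ lie
in one well-based set. Products of summable families are summable, so
by Fact~\ref{fact:subst} a series can be evaluated on the whole range
of its variables. Series form a ring closed under partial derivatives
and identification of variables, and evaluation respects products and
infinite sums. Bounded series take finite values. Substituting a tuple
$b$ of surreal \textbf{parameters} for some variables of a real series,
and expanding, gives a series $S(z,x;b)$ in the other variables.

If $f\in\T^{>\R}$, induction on $n$ shows that all $m(f)$, $m\in\G_n$,
lie in one $\T_{N,d}$. Therefore $\T$ is closed under real series, and
the maps $f\mapsto f(x)$ commute with them.

\begin{rem}\label{rem:dickson}
We use two standard finiteness properties.
\begin{enumerate}
\item A subset of a finite product of well-based sets has finitely many
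maximal elements for the product order, and each of its elements lies
below one of them. So a real series $S$ is a finite sum
$\sum_im^{(i)}(x)E_i$ with $m^{(i)}\in\supp S$ and $E_i$ bounded.
\item Given finitely many well-based subsets of an ordered abelian
group, the products of one element from each form a well-based set, and
each product arises in finitely many ways.
\end{enumerate}
\end{rem}

A \textbf{scale} for a variable $v$ is $\fd=1$ if $v$ is analytic,
$\fd=\omega^{-1}$ if $v$ has height $0$, and any $\fd\in\G_n$ with
$\fd>\G_{n-1}$ if $v$ has height $n\geq1$. We need the following form
of Taylor's formula; sharper versions in one variable are in
\cite{BaM}.

\begin{lem}\label{lem:taylor}
Let $S$ be a series, let $\fd$ be a scale for one of its variables $v$,
and put $S_j=\fd(v)^{-j}\partial_v^jS/j!$. The supports of the $S_j$
lie in a single product of well-based sets, and each of their elements
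lies below an element of $\supp S$. If $v$ and $v+\delta$ are in the
range of the variable and $\delta\fd(v)$ is infinitesimal, then
\[
S(\dots,v+\delta,\dots)=\sum_jS_j(\dots,v,\dots)\,(\delta\fd(v))^j.
\]
In particular, if $v$ has height $n$ and $m\in\G_n$, then
$m(v+\delta)/m(v)-1$ is a finite multiple of $\delta\fd(v)$.
\end{lem}

\begin{proof}
If $v$ is analytic or has height $0$, then
$\supp S_j\subseteq\supp S$, and the formula is the usual Taylor or
binomial expansion. We proceed by induction on the height $n\geq1$.

For $m\in\G_n$, the support of $\fd^{-j}\partial^jm$ lies in the coset
$\fd^{-j}m\G_{n-1}$, which is below $m$ if $j>0$. Let $m$ range in a
well-based set, and suppose that there is a strictly increasing
sequence of monomials taken from the supports of
$\fd^{-j_i}\partial^{j_i}m_i$. After extraction, $(m_i)$ is weakly
decreasing and $(j_i)$ is constant or strictly increasing. The first
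case is impossible because derivation preserves summability. In the
second case the cosets strictly decrease, which is also impossible.
This proves the assertions on supports, and shows that the right-hand
side is summable term by term.

It remains to prove the formula for $m=\omega^re^a$ with
$a\in\T_{n-1}$. By induction,
$a(v+\delta)-a(v)=\sum_{j\geq1}(\partial^ja)(v)\delta^j/j!$, and all
the summands are infinitesimal. Substituting this sum in the
exponential series and multiplying by $e^{a(v)}(v+\delta)^r$ gives the
formula, by the formal chain rule.
\end{proof}

\subsection{Towers}

\begin{defn}
A \textbf{tower} is a finite sequence of expressions
$f_0=t,f_1,\dots,f_r$, its \textbf{members}, each of which after the
first is a surreal constant, or is obtained from earlier members by
$+$, $\cdot$, $\exp$, $\log$ or a series $S(z,x;b)$ with $S$ real. The
tower is \textbf{defined} at $t\in\no$ if the arguments of the
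logarithms are positive and those of the series are in range.

The tower has \textbf{weight} at most $w$ if there are members
$g_1,\dots,g_q$ and positive integers $n_1,\dots,n_q$, with sum at most
$w$, such that every variable of height $n\geq1$ not filled by a
parameter is filled by some $g_l$ with $n\leq n_l$.
\end{defn}

\begin{rem}\label{rem:derivatives}
Let $F$ be a member of a tower defined at $a$. The chain rule expresses
each derivative $F^{(j)}(a)$ as a polynomial in the values $f_i(a)$,
the inverses of the arguments of the logarithms, and the partial
derivatives of the real series of the tower at their arguments. This
polynomial does not depend on $a$ or on the parameters.

All these numbers lie in a Hahn subfield of $\no$ which is a set. For
$|\delta|$ smaller than all its positive elements, the expansions of
Lemma~\ref{lem:taylor} compose like formal power series. Thus
$F(a+\delta)=\sum_jF^{(j)}(a)\delta^j/j!$ whenever the tower is defined
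at $a+\delta$. Consequently, if $a$ is a limit of zeros of $F$, then
all $F^{(j)}(a)$ vanish. If they all vanish, then $F=0$ at all points
close enough to $a$ where the tower is defined.
\end{rem}

\subsection{Convex subrings}

Let $\Tae$ be the theory of the real field with restricted analytic
functions and $\exp$. We include symbols for inverses, roots and
$\log$. Let $\cL_0$ be this language with a further predicate $\cO$.

\begin{fact}\label{fact:convex}\
\begin{enumerate}
\item $\Tae$ is o-minimal, has quantifier elimination and a universal
axiomatization, and its definable functions are eventually bounded by
iterated exponentials \cite{DMM94}. The field $\no$ is a model
\cite{DE}.
\item The $\cL_0$-theory of models of $\Tae$ with a proper convex
subring $\cO$ closed under $\exp$ has quantifier elimination and is
weakly o-minimal \cite[\S3]{DL}.
\item Let $K$ be a model of the latter theory. A cut of $K$ determines
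a unique $\cL_0$-type, unless it is the image, under a function
definable over $K$ in $\Tae$, of the cut $\cO\cap K<v<K^{>\cO}$. In
that case there are two types, according to whether $v\in\cO$
\cite[\S3]{DL}.
\end{enumerate}
\end{fact}

\section{Truncations}

\subsection{Coarse expansions}

In an elementary extension of $\no$ the residue field can be larger
than $\R$. We make room for it by coarsening the valuation of $\no$.

\begin{defn}
A \textbf{gauge} is a convex subring $\cO$ of $\no$ closed under $\exp$
with $\omega\notin\cO$. The ring $\cO_0$ of finite numbers is a gauge.
\end{defn}

Fix a gauge. Let $k$ be the field of numbers all of whose monomials are
units of $\cO$. It is closed under $\exp$, $\log$ and restricted
analytic functions. Let $\Nf$ be the group of all $e^\gamma$ with
$\supp\gamma>\cO$. By splitting its logarithm, each element of $\M$
factors uniquely as a monomial of $k$ times an element of $\Nf$. Hence
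\[
\no=k((\Nf)).
\]
\emph{From now on the relations $\prec,\preceq,\asymp,\sim$ refer to
the valuation ring $\cO$. Unless we mention $\M$, the words monomial,
term, coefficient, support, truncation and purely infinite refer to
$k((\Nf))$.} We write $u|\n$ for the part of $u$ with monomials
$\succ\n$. A \textbf{segment} of $u$ is a difference of two
truncations, counting $u$ itself as a truncation. The support of a
series is now a set of pairs $(m,\n)$ with $\n\in\Nf$; we call these
$\n$ its \textbf{constant monomials}.

A tuple of arguments of a series is \textbf{regular} if it is in range
and the infinite variables have values $>\cO$. A tower is
\textbf{regular} at $t$ if it is defined there and all its series have
regular arguments.

Let $\Delta$ be a convex subgroup of $\Nf$, and put
$N_\Delta=k((\Delta))$. The \textbf{class} of $u\neq0$ is the coset
modulo $\Delta$ of its leading monomial. We call $u$
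\textbf{$\Delta$-small}, a \textbf{$\Delta$-unit} or
\textbf{$\Delta$-large} if its class is below, equal to or above
$\Delta$. Zero is $\Delta$-small, and \textbf{$\Delta$-bounded} means
not $\Delta$-large. A number is \textbf{homogeneous} if its support
lies in one coset. The field $N_\Delta$ is closed under $\log$ and
restricted analytic functions. Exponentials of its elements are
homogeneous, as are real powers of positive homogeneous numbers.

For $b>\cO$ and $n\geq1$, let
\[
\Delta(b,n)=\{\n\in\Nf:\n^{\pm1}\prec\fd(b)
\text{ for all scales $\fd$ of height $n$}\}.
\]
This is a convex subgroup, since square roots of scales are scales.

\begin{lem}\label{lem:delta}
Let $b>\cO$, $n\geq1$ and $m\in\G_n$.
\begin{enumerate}
\item $m(b)$ is a $\Delta(b,n)$-unit if and only if $m\in\G_{n-1}$. In
particular, $b$ is a $\Delta(b,n)$-unit.
\item If $\delta$ is $\Delta(b,n)$-small, then
$\delta\fd(b)\preceq|\delta|^{1/2}$ for some scale $\fd$ of height $n$.
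Hence $m(b+\delta)\sim m(b)$ and $\Delta(b+\delta,n)=\Delta(b,n)$.
\item If $\Delta\supseteq\Delta(b,n)$ and $b\in N_\Delta$, then
$\log m(b)\in N_\Delta$ and $m(b)$ is homogeneous.
\end{enumerate}
\end{lem}

\begin{proof}
If $m>1$, then $m>\omega^r$ for some real $r>0$, so $m(b)\succ1$. Now
(1) follows from the convexity of $\G_{n-1}$. In (2) we have
$\delta\preceq1/\fd_0(b)$ for some scale $\fd_0$; take
$\fd=\fd_0^{1/2}$ and apply Lemma~\ref{lem:taylor}. For (3), we show by
induction on $j\leq n$ that $\log m(b)\in N_\Delta$ for $m\in\G_j$.
This is clear for $j=0$. If it holds for $j<n$, these $m(b)$ are
homogeneous $\Delta$-units, so $a(b)\in N_\Delta$ for all $a\in\T_j$.
This gives the assertion for $j+1$.
\end{proof}

\subsection{Splitting}

A ring $R$ with $\R\subseteq R\subseteq\no$ is \textbf{truncation
closed} if it contains the truncations, coefficients, monomials and
inverse monomials of its elements. For $m$ in the support of a real
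series $S$ with parameters $b$, we write $m(b)$ for the factor of $m$
in the parameter variables.

\begin{prop}\label{prop:split}
Let $R$ be truncation closed and $n\geq-1$. If $n\geq0$, assume that
$m(b)\in R$ for all $m\in\G_n$ and $b\in R^{>\cO}$. Let $\cS$ be the
$R$-module generated by the series $S(z,x;b)$, where $S$ is real and
$b$ is a regular tuple from $R$ filling variables that are analytic or
of height at most $n$. Then every $F\in\cS$ \textbf{splits}: for each
$\n\in\Nf$ we can write $F=F_>+F_=+F_<$, where
\begin{enumerate}
\item $F_>\in\cS$ has all its constant monomials $\succ\n$;
\item $F_=$ is a finite sum of series $rS(z,x;c)$, with $r\in R\cap k\n$
and only analytic parameters $c$, taken from $R\cap k$;
\item $F_<$ is a finite sum of multiples $rS(z,x;b)$ of generators,
with $r\in R$ and $r\,m(b)\prec\n$ for all $m\in\supp S$.
\end{enumerate}
\end{prop}

The three summands are necessarily the parts of $F$ above, at and below
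$\n$. The point of (3) is that $F_<$ is small without any cancellation.

\begin{proof}
Sums of split series split. We show that $rF$ splits if $F$ splits and
$r\in R$. As $\fr$ decreases in $\supp r$, the sets of constant
monomials of $F$ that are $\succ\n/\fr$, respectively $\succeq\n/\fr$,
decrease. They are initial segments of a reverse well-ordered set, so
they take finitely many values. Write $r$ as a finite sum of segments
$r'$ on whose supports both sets are constant. If $r'$ has leading
monomial $\fr$, split $F$ at $\n/\fr$. Then $r'F_>$ satisfies (1) and
$r'F_<$ satisfies (3). If $F_=\neq0$, then $r'$ is a single term, and
$r'F_=$ satisfies (2).

Now let $F=S(z,x;b)\neq0$. We use induction on the sum of the heights
$n_l$ of the infinite parameter variables, and secondly on the natural
sum of the order types of the supports of the $b_l$. Let $\Delta$ be
the largest group $\Delta(b_l,n_l)$ with $n_l\geq1$, or $\{1\}$ if
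there is none. The \emph{ratios} of $b_l$ are its monomials if $b_l$
fills an analytic variable, and its monomials divided by the leading
one otherwise. Let $\Delta^*$ be the convex subgroup generated by
$\Delta$ and all ratios.

By Lemma~\ref{lem:delta}(3), the constant monomials coming from the
summand of $S$ indexed by $m$ all lie in the $\Delta^*$-class of
$m(b)$. We put the summands whose class is above that of $\n$ into
$F_>$, and those whose class is below into $F_<$. So we may assume that
every $m(b)$ has the $\Delta^*$-class of $\n$.

If $\Delta^*=\{1\}$, the analytic parameters lie in $k$, and the others
are single terms filling variables of height $0$. By
Remark~\ref{rem:dickson}(2), finitely many monomials in the parameter
variables occur. Thus $F$ has the form (2).

Suppose that $\Delta^*=\Delta\neq\{1\}$, say
$\Delta=\Delta(b_1,n_1)$. By Remark~\ref{rem:dickson}(2) and
Lemma~\ref{lem:delta}(1), the monomials applied to $b_1$ lie in
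finitely many cosets of $\G_{n_1-1}$. So $F$ is a finite sum of series
$m(b_1)S'(z,x;b)$ in which $b_1$ fills a variable of height $n_1-1$.
These split by induction and the first paragraph.

Finally, suppose that $\Delta^*\neq\Delta$. Let $\n_0$ be the largest
leading monomial of the $m(b)$. Since $\n/\n_0\in\Delta^*$, there is a
ratio $\rho\notin\Delta$ with $\rho^J\n_0\prec\n$ for large $J$. Let
$\rho$ come from the monomial $\fr$ of $b_l$, and write
$b_l=b'+\delta$ with $b'=b_l|\fr$. Then $b'$ is regular and has shorter
support. Each term $\delta^j\partial^jS/j!$ of the Taylor expansion at
$b'$ therefore splits. We claim that the remainder of order $J$ has the
form (3) for large $J$.

If the variable is analytic, the integral form of the remainder,
applied to each analytic coefficient, gives
$\delta^J\widetilde S(z,x;b,b')$ with $\widetilde S$ real and
$\supp\widetilde S\subseteq\supp S$. As $\delta\asymp\rho$, the claim
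follows. Otherwise $\delta\asymp\rho b_l$, and there is a scale with
$\delta\fd(b')\preceq\rho^{1/4}$. This is clear in height $0$, and
follows from Lemma~\ref{lem:delta}(1),(2) in positive height. In both
cases $m(b')\sim m(b_l)$ for $m\in\G_{n_l}$. Write
$\delta\fd(b')=z_0/x_0$, with $x_0=\rho^{-1/8}\in R$ and $z_0\in R$
infinitesimal. By Lemma~\ref{lem:taylor}, the remainder
$\sum_{j\geq J}S_jz_0^jx_0^{-j}$ is a real series with the new
parameters $z_0,x_0$, whose parameter factors are all
$\preceq\n_0\rho^{J/8}$. This proves the claim.
\end{proof}

\subsection{Closed fields}

\begin{defn}
A \textbf{closed field} is a truncation closed subfield $K\ni\omega$ of
$\no$ which is a set and is closed under $\exp$, $\log$, and real
series at regular tuples. A \textbf{$K$-series} is a series $S(z,x;b)$
with $S$ real and $b$ a regular tuple from $K$. A tower is
\textbf{over $K$} if its constants lie in $K$ and its series are
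$K$-series.
\end{defn}

The smallest closed field is $\T$, and every subset of $\no$ lies in a
closed field. The $K$-series form a $K$-algebra, since each element of
$K^*$ is of the form $\pm b/b'$ with $b,b'\in K^{>\cO}$.

\begin{cor}\label{cor:Kseries}
Let $K$ be closed and let $F$ be a $K$-series.
\begin{enumerate}
\item The constant monomials of $F$ lie in $K$. The part of $F$
supported on $Y\times I$ is a $K$-series, for any set $Y$ of monomials
in $x$ and any convex $I\subseteq\Nf$. So is the part supported on any
downward closed subset of $\supp F$.
\item If $F$ has no infinite variables and no constant monomial other
than $1$, then it is a finite sum of functions $r\,c(z,b)$, with $c$
restricted analytic and $r,b$ from $K\cap k$.
\item $F$ is a finite sum of series $c\n\,m(x)E(z,x;b)$, where $E$ is
bounded, $b$ is a regular tuple from $K$, $c\n$ is a positive term in
$K$, and $(m,\n)$ lies below an element of $\supp F$.
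\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:split} with $R=K$. The form of $F_=$ gives
(2) and the first assertion of (1). We can restrict to $I$ by
subtracting truncations, and to $Y$ by deleting summands of the real
series. By Remark~\ref{rem:dickson}(1), a downward closed subset of
$\supp F$ is a finite disjoint union of sets $(Y\times I)\cap\supp F$,
each lying below one of its elements. This proves (1), and reduces (3)
to the case where the support lies below a given pair $(m_0,\n_0)$.

In that case, split at $\n_0$, so that $F=F_=+F_<$. Delete from the
real series involved all summands whose monomial in $x$ is not
$\leq m_0$; this does not change $F$. Remark~\ref{rem:dickson}(1) now
gives a finite sum of series $r\,m(x)E$ with $m\leq m_0$, $r\in K^*$
and $r\preceq\n_0$. Let $c\n$ be twice the leading term of $|r|$, and
put $r/c\n$ into $E$ as an analytic parameter.
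\end{proof}

\begin{rem}\label{rem:maximal}
Let $K$ be closed for $\cO_0$. Then
$\cO_K=\{u\in\no:|u|<K^{>\R}\}$ is a gauge with
$\cO_K\cap K=\cO_0\cap K$. The logarithm of a monomial of $K$ has its
support in $K^{>\R}$. Hence the elements of $K$ have the same
expansions for the two gauges, and $K$ is also closed for $\cO_K$.
\end{rem}

\section{Generators}

Fix a gauge and a closed field $K$.

\begin{defn}
A \textbf{generator} is a number $y\notin K$ of one of three kinds:
\begin{enumerate}
\item \textbf{residual}: $y\in k$;
\item \textbf{immediate}: $y$ has no last term, and all its proper
truncations lie in $K$;
\item \textbf{nested}: $y=y_0$, where $y_i=\log\n_i=a_i\pm\n_{i+1}$ for
all $i\in\N$, with $\n_i\in\Nf\setminus K$, $a_i\in K$ and
$\supp a_i\succ\n_{i+1}$.
\end{enumerate}
\end{defn}

In the nested case $\n_i\succ1$ for $i\geq1$, and we define functions
$Y_0(t)=t$ and $Y_{i+1}(t)=\log(\pm(Y_i(t)-a_i))$, so that
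$Y_i(y)=y_i$.

A \textbf{$K$-interval} is an open interval of $\no$ with endpoints in
$K\cup\{\pm\infty\}$. The \textbf{neighborhoods} of a residual or
immediate generator are the $K$-intervals containing it. Those of a
nested generator are the classes
\begin{equation}\label{eq:nbhd}
\{t:Y_i(t)\text{ is defined and }\fa\prec\exp Y_i(t)\prec\fb\},
\end{equation}
where $\fa\prec\n_i\prec\fb$ and
$\fa,\fb\in(\Nf\cap K)\cup\{0,\infty\}$. Each of these contains one
with index $i+1$. Indeed, $\fa\prec\exp Y_i(t)$ means
$(a_i-\log\fa)\pm\exp Y_{i+1}(t)>\cO$. This holds as soon as
$\exp Y_{i+1}(t)$ has the same dominance relations as $\n_{i+1}$ with
$1$ and $a_i-\log\fa$. The same applies to $\fb$.

The \textbf{narrow neighborhoods} of a residual generator are the
classes $\{t\in\cO:c<\res t<d\}$, where $\res t$ is the coefficient of
$1$ in $t$, and $c<y<d$ with $c,d\in(K\cap k)\cup\{\pm\infty\}$. For
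the other generators all neighborhoods count as narrow. Both families
are directed, their elements are convex and meet $K$, and every
neighborhood contains a narrow one. \emph{Near $y$} means on some
neighborhood, and germs are taken in this sense.

A \textbf{change of variable} is a composition of maps $s\mapsto e^s$
and $s\mapsto a+bs$, with $a\in K$ and $b\in K^*$. It is strictly
monotone and maps $K$-intervals onto $K$-intervals. Composing a tower
with it does not increase the weight.

\begin{prop}\label{prop:generator}
Every $u\in\no\setminus K$ has the form $\sigma(u^*)$, where $\sigma$
is a change of variable and $u^*$ lies in all narrow neighborhoods of a
generator $y$. One can take $y$ in any closed field containing $K$ and
$u$.
\end{prop}

\begin{proof}
Put $u_0=u$. Given $u_i\notin K$, let $v$ be its shortest truncation
not in $K$. If $v$ has no last term, take $y=v$ and $u^*=u_i$. An
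element of $K$ between them would have $y$ as a truncation, so there is
none. Otherwise $v=a_i+c\n$, with $a_i\in K$ and last term $c\n$. If
$\n\in K$, take $y=c$ and $u^*=(u_i-a_i)/\n$. If $\n\notin K$, put
$\n_{i+1}=\n$ and $u_{i+1}=\log|u_i-a_i|$, and continue. The purely
infinite part of $u_{i+1}$ is $\log\n_{i+1}\notin K$.

Suppose that the process never stops. For $i\geq1$, the truncation $v$
of $u_i$ is then a truncation of $\log\n_i$. Let $\m_i=\n_i\m_i'$ be
the leading monomial of $u_{i-1}-a_{i-1}$ in $\M$, where $\m_i'\in k$.
Then $\log\m_i=\log\n_i+\log\m_i'$ with $\log\m_i'\in\cO$. In its
expansion over $\M$, the monomial $\m_{i+1}>\cO$ occurs right after
$a_i$. By Fact~\ref{fact:t4}, $\log\m_i=a_i\pm\m_{i+1}$ for large $i$.
Hence, from some index $j$ on, $\m_i'=1$ and
$\log\n_i=a_i\pm\n_{i+1}$. So $y=\log\n_j$ is a nested generator. As
$\exp u_i\asymp\n_i$ for $i\geq j$, we may take $u^*=u_j$.
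\end{proof}

\begin{defn}
A function $F$ defined near a generator $y$ is \textbf{stable} if:
\begin{enumerate}
\item near $y$ it has the sign of $F(y)$, where $0$ counts as a sign;
\item if $F(y)\notin\cO$, then $F\notin\cO$ near $y$;
\item if $F(y)\in\cO$, then $F\in\cO$ on a narrow neighborhood of $y$.
\end{enumerate}
\end{defn}

If $F$ is stable, so are $\pm e^F$ and any function $G$ with $G\sim F$
near $y$. We call a tower \textbf{classical} if it uses only constants
from $K\cap k$, ring operations, $\exp$, $\log$ and restricted analytic
functions.

\begin{lem}\label{lem:base}
Let $b\in K$.
\begin{enumerate}
\item If $y$ is nested, then $b+\sum_ir_iY_i$ is stable for every
finite real linear combination of the $Y_i$.
\item Let $y$ be residual, and let $F$ be a member of a classical tower
defined at $y$. Then the tower is defined near $y$, and $F+b$ is
stable. If $F(y)=0$, then $F$ vanishes on every neighborhood on which
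the tower is defined.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that there is a least $j$ with $r_j\neq0$. The
function equals $b'+\sum_{i\geq j}\pm r_i\exp Y_{i+1}$ with $b'\in K$.
For each $i$, near $y$ we have
$1\prec\exp Y_{i+2}\preceq Y_{i+1}\prec\exp Y_{i+1}$. Moreover
$b'\not\asymp\n_{j+1}$. So near $y$ the function is asymptotic to
whichever of $b'$ and $\pm r_j\exp Y_{j+1}$ dominates at $y$, and it
lies outside $\cO$.

(2) By Fact~\ref{fact:convex}(1), the tower is defined and $F+b$ has
constant sign on a $K$-interval around $y$. We have $F(y)\in k$. If
$b\notin\cO$, then $|F|<|b|/2$ near $y$. On a narrow neighborhood,
induction along the tower gives $F(t)\in\cO$ and
$\res F(t)=F(\res t)$. This proves stability. Over $\R$, a classical
tower defined on an interval has analytic members, so they obey the
identity theorem. This is a first-order statement about the constants,
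so it holds in $\no$. The last assertion follows.
\end{proof}

\section{The identity theorem}

We prove the next two theorems together, by induction on the weight.

\begin{thm}\label{thm:local}
Let $K$ be closed for some gauge and let $y$ be a generator. A tower
over $K$ which is regular at $y$ is regular near $y$, and its members
are stable.
\end{thm}

\begin{thm}\label{thm:identity}
Let a tower be defined on a convex class $U\subseteq\no$. If one of its
members vanishes on a non-trivial interval in $U$, then it vanishes on
$U$.
\end{thm}

Assume both results for weights less than $w$. Until
Subsection~\ref{sub:crossing}, fix $K$, $y$ and a tower as in
Theorem~\ref{thm:local}, of weight at most $w$. Let $g_1,\dots,g_q$ and
$n_1,\dots,n_q$ witness this. After discarding the unused $g_l$, we
have $g_l(y)>\cO$. Let $\Delta$ be the largest of the groups
$\Delta(g_l(y),n_l)$, and number the $g_l$ so that it is attained at
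$l=1$. If $q=0$, let $\Delta=\{1\}$.

We may assume that one of the following holds:
\begin{enumerate}
\item[(I)] $y\in N_\Delta$;
\item[(II)] $y$ is nested and $\n_i\notin\Delta$ for all $i\geq1$;
\item[(III)] $y$ is immediate and no tail of its support lies in one
coset of $\Delta$.
\end{enumerate}
Indeed, a nested $y$ with $\n_i\in\Delta$ can be replaced by $y_i$. An
immediate $y$ whose support lies in one coset from $\n$ on can be
replaced by $(y-y|\n)/\n$. These changes of variable preserve the
filter of neighborhoods and lead to (I). Note that if $q=0$, then (I)
means that $y$ is residual.

\subsection{Frames}

We construct a ring of germs at $y$ which will contain the members of
the tower. It depends on two lists, the \emph{centers} and the
\emph{exponents}, which together form a \textbf{frame}.

The centers are germs $\hat g_l$, for some of the indices $l$. They
determine a ring $\cC$ of \textbf{coefficient germs}, given by
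\textbf{admissible} towers, as follows.
\begin{itemize}
\item In cases (II) and (III), $\cC$ consists of the constants in
$K\cap N_\Delta$.
\item In case (I) with $q=0$, it consists of the members of classical
towers defined at $y$.
\item In case (I) with $q>0$, it consists of the germs $c$ with
$c(y)\in N_\Delta$ that are members of a tower over $K$, regular at
$y$, of the following form. Each variable of positive height is filled
by a parameter or by a center $\hat g_l$. In the latter case its height
is at most $n_l$, and less than $n_1$ if $l=1$.
\end{itemize}
We require each center $\hat g_l$ to be a coefficient germ with respect
to the earlier centers, given by a fixed tower, with
$\hat g_l(y)-g_l(y)$ being $\Delta$-small. In the third case admissible
towers then have weight less than $w$. By induction, or by
Lemma~\ref{lem:base}(2), we have in all cases:
\begin{enumerate}
\item[(C1)] the elements of $\cC+K$ are stable;
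\item[(C2)] if $c\in\cC$ and $c(y)=0$, then $c$ vanishes on every
neighborhood on which its admissible tower is defined.
\end{enumerate}
The ring $\cC$ contains $K\cap N_\Delta$. It contains $\log|c|$ for
$0\neq c\in\cC$, and it contains $e^c$ whenever $c\in\cC$ and
$e^{c(y)}$ is a $\Delta$-unit.

The exponents are germs $A_i$ such that
\begin{equation}\label{eq:indep}
b+\sum_ir_iA_i(y)\text{ is $\Delta$-large for all $b\in K$ and all
real $r\neq0$ of finite support.}
\end{equation}
Let $\cH$ be the group of germs
\begin{equation}\label{eq:H}
h=\pm\n\exp\Big(c+\sum_ir_iA_i\Big)\qquad(\n\in\Nf\cap K,\ c\in\cC).
\end{equation}
We call $r$ the \textbf{index} of $h$. The logarithm of a positive
$\Delta$-unit is $\Delta$-bounded, so \eqref{eq:indep} gives:
\begin{enumerate}
\item[(H)] if $h(y)$ has the class of an element of $K^*$, then $h$ has
index $0$; if $h(y)$ is a $\Delta$-unit, then $h\in\cC$.
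\end{enumerate}
For the second assertion, note that $\log\n$ is then $\Delta$-bounded
and purely infinite, so it lies in $K\cap N_\Delta$. The non-zero
coefficient germs lie in $\cH$. So does $m(\hat g_l)$ for
$m\in\G_{n_l}$: its logarithm involves only a series of height $n_l-1$
in $\hat g_l$, and lies in $\cC$ by Lemma~\ref{lem:delta}(2),(3).

In case (III), for each term $y_\n\n$ of $y$ put
\[
\zeta_\n(t)=\frac{t-y|\n}{2y_\n\n}.
\]
Then $\zeta_\n(y)\sim1/2$, and $|\zeta_\n|\leq1$ near $y$.

Let $\cR$ be the ring of germs $S(z,x)$, where $S$ is a $K$-series
whose variables are filled as follows:
\begin{itemize}
\item analytic variables by germs $c\in\cC$ with $|c(y)|\leq1$, or, in
case (III), by germs $\zeta_\n$;
\item variables of height $0$ by germs $h\in\cH$ with $h(y)>\cO$;
\item variables of positive height at most $n_l$ by $\hat g_l$.
\end{itemize}
These germs are defined near $y$ once $\cH$ is known to consist of
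stable germs. Each $m(x)$ then belongs to $\cH$, and $\cR$ contains
$K$, $\cC$ and $\cH$.

Finally, we require the list of exponents to be built as follows. It
starts with all the $Y_i$, $i\geq1$, in case (II), and it starts empty
otherwise. Then finitely many germs are added, each belonging to the
ring $\cR$ defined by the previous list. The initial list satisfies
\eqref{eq:indep}, because the monomials $\n_{i+1}$ are distinct,
$\Delta$-large and outside $K$. Since $Y_i=a_i\pm\exp Y_{i+1}$ in case
(II), in all cases $\cR$ contains $t$ and $\log|h|$ for $h\in\cH$.

\subsection{Preparation}

A germ is \textbf{small} if it is a finite sum $\sum_i\varepsilon_iE_i$,
where $\varepsilon_i\in\cH$, the number $\varepsilon_i(y)$ is positive
and $\Delta$-small, and $E_i$ is a bounded real series whose variables
are filled as above or by regular parameters from $K$. Small germs are
closed under sums, and under multiplication by germs $h\in\cH$ such
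that $h(y)$ is $\Delta$-bounded.

\begin{prop}\label{prop:prep}
For every frame, each $F\in\cR$ is either the zero germ or of the form
$h(1+\eta)$, with $h\in\cH$ and $\eta$ small. All elements of $\cR$ are
stable.
\end{prop}

\begin{proof}
We use induction on the number of added exponents. For $h\in\cH$, the
germ $\log|h|$ is stable. If no exponent was added, this is (C1) or
Lemma~\ref{lem:base}(1). Otherwise $\log|h|$ lies in the ring of the
previous list. Therefore $\cH$ consists of stable germs, the elements
of $\cR$ are given by towers over $K$ that are regular near $y$, and
small germs are $\prec1$ near $y$. So the first assertion implies the
second.

Let $F=S(z,x)$. Fix a neighborhood $U$ on which the finitely many
arguments are regular and are given by fixed towers, regular on $U$. We
take admissible towers for the coefficient germs, and expressions
\eqref{eq:H} for the arguments of height $0$.

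\smallskip
\emph{Step 1: no $\zeta_\n$ occurs.} For a coset $\kappa$ of $\Delta$,
let $S_\kappa$ be the part of $S$ supported on the pairs $(m,\n)$ such
that $m(x(y))\n$ has class $\kappa$. The classes that occur form a
well-based set, and $F=\sum_\kappa S_\kappa(z,x)$ on $U$. We claim that
\begin{equation}\label{eq:class}
S_\kappa(z,x)=h_\kappa c_\kappa\quad\text{on }U,
\end{equation}
where $h_\kappa\in\cH$ has class $\kappa$ at $y$, and $c_\kappa\in\cC$
has an admissible tower defined on $U$.

By Remark~\ref{rem:dickson}(2), there are finitely many possibilities
in $S_\kappa$ for the classes of the separate factors $m_l(x_l(y))$ and
$\n$. By Corollary~\ref{cor:Kseries}(1), $S_\kappa$ is thus a finite
sum of products $m(x)\n S'$, where $\n\in K$ and $S'$ is a $K$-series
in whose support all these factors are $\Delta$-units. Such an $S'$
does not involve the variables of height $0$ whose value at $y$ is
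$\Delta$-large. The remaining ones are filled by coefficient germs, by
(H). By Lemma~\ref{lem:delta}(1),(2), the monomials applied to
$\hat g_1$ lie in $\G_{n_1-1}$. The value of $S'(z,x)$ at $y$ lies in
$N_\Delta$, by Lemma~\ref{lem:delta}(3). Hence $S'(z,x)\in\cC$, with an
admissible tower defined on $U$. In case (I) with $q=0$ no infinite
variable remains, and here we use Corollary~\ref{cor:Kseries}(2).

On $U$, each prefactor $m(x)\n$ has the form \eqref{eq:H}, where $c$
has an admissible tower defined on $U$. The prefactors all have class
$\kappa$, hence the same index. So the exponents cancel in their
quotients, and these quotients are coefficient germs with admissible
towers defined on $U$. Taking one prefactor as $h_\kappa$ proves
\eqref{eq:class}.

By (C2), every $c_\kappa$ vanishing at $y$ vanishes on $U$. If they all
do, then $F=0$ on $U$. Otherwise let $\kappa$ be the largest class with
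$c_\kappa(y)\neq0$, and put $h=h_\kappa c_\kappa$. On $U$, the
difference $F-h$ is the part of $S$ formed by the classes below
$\kappa$. Its support is downward closed in $\supp S$, so $(F-h)/h$ is
small by Corollary~\ref{cor:Kseries}(1),(3).

\smallskip
\emph{Step 2: case (III).} The coefficient germs are now parameters. If
$\n,\n'\in\supp y$ and $\n'/\n$ is $\Delta$-small, then
\begin{equation}\label{eq:recenter}
\zeta_\n=\alpha+\beta\zeta_{\n'},
\end{equation}
where $\alpha\in K$, the difference $\alpha-\zeta_\n(y)$ is
$\Delta$-small, and $\beta$ is a $\Delta$-small term in $K$. By
Lemma~\ref{lem:taylor} we can express $F$ using a single $\zeta_\n$.
Expanding once more, for all sufficiently small $\n\in\supp y$ we get
\[
F=S(\zeta_\n,x),\qquad S(\zeta,x)=\sum_j\beta^jS_j(x)\zeta^j,
\]
where $S$ and the $S_j$ are $K$-series, and the supports of the $S_j$
lie in one product of well-based sets. Each class then involves
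finitely many $j$. Applying \eqref{eq:class} to each $j$ gives
\[
S(\zeta,x(t))=\sum_\kappa h_\kappa(t)P_\kappa(\zeta)
\qquad(t\in U,\ |\zeta|\leq1),
\]
with $P_\kappa\in\cC[\zeta]$. If all $P_\kappa$ are zero, then $F=0$.
Otherwise, as in Step 1,
\[
S(\zeta,x)=h_\n\big(P_\n(\zeta)+\eta_\n(\zeta,x)\big)
\]
with $h_\n\in\cH$, $0\neq P_\n\in\cC[\zeta]$ and $\eta_\n$ small.

Let $\alpha_\n\in\cC$ be the part of $\zeta_\n(y)$ supported in
$\Delta$. It is the number $\alpha$ in \eqref{eq:recenter} when $\n'$
is the first monomial of $y$ in a coset below that of $\n$. Hence
$P_\n(\zeta_\n)-P_\n(\alpha_\n)$ is small, and we are done if
$P_\n(\alpha_\n)\neq0$.

\smallskip
\emph{Step 3: $P_\n(\alpha_\n)\neq0$ for some $\n$.} We adapt the
classical argument for pseudo-Cauchy sequences in henselian fields.
Suppose that $P_\n(\alpha_\n)=0$ for all small $\n$. Let $d$ be the
multiplicity of $\alpha_\n$ in $P_\n$, and substitute
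\eqref{eq:recenter}. At $t=y$, the coefficient of $\zeta_{\n'}^j$ is
\[
h_\n(y)\beta^j\big(P_\n^{(j)}(\alpha_\n)/j!+\text{a $\Delta$-small number}\big).
\]
For $j=d$ it has the class of $h_\n(y)\beta^d$, and for $j>d$ it has a
smaller class. Thus $\deg P_{\n'}\leq d\leq\deg P_\n$. If
$\deg P_{\n'}=d$, then $h_{\n'}$ and $h_\n$ have the same index, by
(H). It follows that there are fixed $d\geq1$ and $r$ such that, for
all small enough $\n$, the polynomial $P_\n$ is a constant multiple of
$(\zeta-\alpha_\n)^d$ and $h_\n$ has index $r$.

Let $S^r$ be the part of $S$ formed by the monomials $m(x)$ of index
$r$. It is the sum of the classes of index $r$, and its formation
commutes with the substitutions \eqref{eq:recenter}. Choose
$a\in U\cap K$, and put
\[
g(t)=\exp\Big(-\sum_ir_iA_i(a)\Big)\,S^r(\zeta_\n(t),x(a)).
\]
This is a $K$-series in $\zeta_\n$, and decreasing $\n$ only restricts
the function. Up to a non-zero constant factor, it equals
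$P_\n(\zeta_\n)$ plus a $K$-series with $\Delta$-small constant
monomials. By Corollary~\ref{cor:Kseries}(3), its derivative of order
$d-1$ is a non-zero constant times
\[
\zeta_\n-\alpha_\n+\varepsilon E(\zeta_\n;b),
\]
with $E$ bounded, $b$ from $K$, and $\varepsilon\in K$ positive and
$\Delta$-small. By Lagrange inversion, this vanishes at
\[
\zeta_\n=\alpha_\n+\sum_{j\geq1}\frac{(-\varepsilon)^j}{j!}\,
\partial_\zeta^{j-1}(E^j)(\alpha_\n;b).
\]
The monoid generated by a well-based set of elements $\leq1$ is
well-based. So the sum is a real series evaluated at
$(\alpha_\n,b,1/\varepsilon)$, and it lies in $K$. There is no other
zero with $\zeta_\n-\alpha_\n$ being $\Delta$-small, since
$E(\zeta;b)-E(\zeta';b)\preceq\zeta-\zeta'$ there, by
Lemma~\ref{lem:taylor}.

Thus $g^{(d-1)}$ has exactly one zero $t_\n$ such that $(t_\n-y)/\n$ is
$\Delta$-small, and $t_\n\in K$. By uniqueness, $t_\n$ does not depend
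on $\n$. Its difference with $y$ is therefore $\prec\supp y$. So $y$ is
a truncation of an element of $K$, a contradiction.
\end{proof}

\subsection{Local behavior}

\begin{proof}[Proof of Theorem~\ref{thm:local} for weight $w$]
We go through the members of the tower in order, enlarging the frame so
that each one lies in $\cR$. Enlarging the frame only enlarges $\cC$,
$\cH$ and $\cR$. By Proposition~\ref{prop:prep}, the members $f$
already treated and the germs $1\pm f$ are stable, so the next step is
regular near $y$. There is nothing to prove for $t$, constants, sums
and products.

By Proposition~\ref{prop:prep} and (H), if $f\in\cR$ and $f(y)$ is
$\Delta$-bounded, then
\begin{equation}\label{eq:center}
f=c+\eta\qquad(c\in\cC,\ \eta\text{ small}).
\end{equation}

Consider a series step. We write each argument as $f=v+\delta$, where
$v$ is an argument allowed in the definition of $\cR$, and
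$\delta\fd(v)=\sum_iE_i/x_i$ for some scale $\fd$, with $E_i$ bounded,
$x_i\in\cH$ and $x_i(y)>\cO$.

For an analytic variable use \eqref{eq:center}. Here $|c(y)|\leq1$,
because $|f(y)|\leq1$ and $c(y)\in N_\Delta$. For a variable of height
$0$ write $f=h(1+\eta)$ and take $v=h$. For a variable of positive
height, $f=g_l$, and $g_l(y)$ is a $\Delta$-unit. The first time this
happens for $l$, we add the germ $c$ of \eqref{eq:center} to the frame
as $\hat g_l$. Then $g_l=\hat g_l+\sum_i\varepsilon_iE_i$. By
Lemma~\ref{lem:delta}(2) there is a scale with
$\varepsilon_i(y)\fd(\hat g_l(y))\prec1$ for all $i$, and we take
$x_i=1/(\varepsilon_i\fd(\hat g_l))$.

Now apply Lemma~\ref{lem:taylor} to the underlying real series, one
argument at a time. It is replaced by
\[
\sum_jS_j\cdot\Big(\sum_iE_i/x_i\Big)^j,
\]
where the $x_i$ fill new variables of height $0$. This is again a real
series. Its support lies in a product of well-based sets, and $j$ is
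determined by the total degree in the $x_i$. So the new member lies in
$\cR$.

For a logarithm, write $\log f=\log h+\log(1+\eta)$. The last summand
is a restricted analytic function of $2\eta$, so it lies in $\cR$.

For an exponential $e^f$, suppose first that
$f(y)-b-\sum_ir_iA_i(y)$ is $\Delta$-bounded for some $r$ and $b\in K$.
We may replace $b$ by its purely infinite part, which is $\log\n$ with
$\n\in\Nf\cap K$. By \eqref{eq:center},
$f=\log\n+\sum_ir_iA_i+c+\eta$, so $e^f\in\cH e^\eta\subseteq\cR$. If
there are no such $r$ and $b$, we add $f$ to the exponents. This
preserves \eqref{eq:indep}, and now $e^f\in\cH$.
\end{proof}

\subsection{Crossing the cuts}\label{sub:crossing}

\begin{proof}[Proof of Theorem~\ref{thm:identity} for weight $w$]
Let $F$ vanish on $[a,a']\subseteq U$, where $a<a'$. By symmetry it
suffices to prove that $F(b)=0$ for $b\in U$ with $b>a'$. Choose a
field $K$, closed for $\cO_0$, containing $a,a',b$ and all constants
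and parameters of the tower. We use the gauge $\cO=\cO_K$ of
Remark~\ref{rem:maximal}.

For this gauge, every neighborhood of a generator $y$ contains a
$K$-interval around $y$. Only the nested case needs proof. If
$0\neq\fa\prec\n_i$, then $\n_i/\fa>c$ for some $c\in K^{>\R}$. The
inequality $\exp Y_i(t)>\fa\sqrt c$ holds at $y$ and implies
$\exp Y_i(t)\succ\fa$. The other bound in \eqref{eq:nbhd} is similar.
Conversely, every $K$-interval around $y$ contains a neighborhood, by
Lemma~\ref{lem:base}(1).

We claim that every $u\in(a,b)\setminus K$ lies in a $K$-interval on
which $F$ has constant sign. Write $u=\sigma(u^*)$ as in
Proposition~\ref{prop:generator}. Then $\sigma(y)$ and $u$ realize the
same cut of $K$, so the tower composed with $\sigma$ is defined near
$y$. It is also regular at $y$. Otherwise, consider the first step that
is not regular. It has an argument $f$ in an infinite variable with
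$f(y)\in\cO$. By Theorem~\ref{thm:local} for the preceding steps,
$f(s)\in\cO\cap K$ for some $s\in K$ at which the tower is defined.
Then $f(s)$ is finite, a contradiction. Theorem~\ref{thm:local} now
proves the claim.

Let $Z$ be the set of $c\in K\cap[a',b]$ such that $F=0$ on $[a,c]$,
and suppose that $b\notin Z$. Choose a surreal $u$ above $Z$ and below
the rest of $K\cap[a',b]$. By the claim, $F$ has constant sign on some
interval $(c,d)\ni u$ with $c,d\in K\cap[a',b]$. Here $c\in Z$ and
$d\notin Z$. By Remark~\ref{rem:derivatives}, $F$ vanishes slightly to
the right of $c$, hence on $(c,d)$, and hence at $d$. So $d\in Z$, a
contradiction.
\end{proof}

This completes the induction.

\begin{cor}\label{cor:narrow}
If $u^*$ lies in all narrow neighborhoods of a generator $y$, then
$u^*$ and $y$ have the same $\cL_0$-type over $K$.
\end{cor}

\begin{proof}
The case distinctions in an $\cL_0(K)$-term are sign conditions. By
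Theorem~\ref{thm:local} and induction on terms, each term agrees near
$y$ with a member of a tower regular at $y$, and so is stable. Now
apply Fact~\ref{fact:convex}(2).
\end{proof}

\section{Embeddings}

The language $\cL$ consists of the ordered ring language, $\exp$,
$\log$, a predicate $\cO$, and a symbol for each real series. For any
gauge, $(\no,\cO)$ is an $\cL$-structure: we give the value $0$ to
$\log$ at non-positive arguments and to series at non-regular tuples.
Inverses and roots are expressible through $\exp$ and $\log$, so we
regard $\cL_0$ as a part of $\cL$.

Let $\Sigma$ be the set of $\forall\exists$-sentences true in
$(\no,\cO_0)$. Bounding the quantifiers avoids the use of a truth
predicate for a proper class; we shall see that $\Sigma$ is complete.
Fact~\ref{fact:convex} applies to its models.

\subsection{Coherence}

Let $K$ be closed for some gauge, and let $M\models\Sigma$. A
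\textbf{relation} of a finite tuple $b$ from $K$ is a real polynomial
in variables $v_i$ and in expressions $S(v_{i_1},\dots,v_{i_p})$ that
vanishes at $b$. Here each $S$ is a real series for which
$(b_{i_1},\dots,b_{i_p})$ is regular.

\begin{defn}
An $\cL$-embedding $\varphi:K\to M$ is \textbf{coherent} if for every
finite tuple $b$ from $K$ there is an $\exists\forall$-formula $D(v)$
such that $M\models D(\varphi b)$, and every relation of $b$ is also a
relation of each tuple satisfying $D$ in $(\no,\cO_0)$.
\end{defn}

Thus a single formula implies all the relations of $b$. Each of these
implications belongs to $\Sigma$. Coherence is preserved under unions
of chains.

\begin{lem}\label{lem:start}
For every $x\in M^{>\cO}$ there is a coherent embedding $\T\to M$
sending $\omega$ to $x$.
\end{lem}

\begin{proof}
Each $f\in\T$ is $g(\log_d\omega)$ for a real series $g$, so $f(x)$ is
given by an $\cL$-term. In $(\no,\cO_0)$, the map $f\mapsto f(x)$ is an
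$\cL$-embedding for every $x>\R$. This is expressed by universal
sentences, so it holds in $M$. For $b=(f_1,\dots,f_p)$, let $D(v)$ say
that $v=(f_1(x),\dots,f_p(x))$ for some $x>\cO$.
\end{proof}

\subsection{Transfer of identities}

Fix a coherent $\varphi:K\to M$ and a generator $y$, and let $p$ be the
$\cL_0$-type of $y$ over $K$. We transport formulas and towers over $K$
to $M$ along $\varphi$. Passing to an elementary extension, we assume
that $M$ is $(|K|+|\cL|)^+$-saturated.

A tower over $K$ is \textbf{good} if it is regular at $y$ and at all
realizations of $p$ in $M$. We write $\tau(t)$ for the tuple of members
of a tower $\tau$. A relation of $\tau(y)$ is \textbf{good} if its
series have regular arguments at $\tau(u)$ for all realizations $u$.

\begin{lem}\label{lem:transfer}
Let $\tau$ be good. There is an $\exists\forall$-formula $D$, true of
$\tau(u)$ for every realization $u$ of $p$, such that the good
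relations of $\tau(y)$ are relations of every tuple satisfying $D$ in
$(\no,\cO_0)$. In particular, they vanish at $\tau(u)$.
\end{lem}

\begin{proof}
Consider those conditions $f>0$, $|f|\leq1$ and $f>\cO$, for members
$f$ of $\tau$, that hold at $y$ and at all realizations. There are
finitely many. By Theorem~\ref{thm:local} and saturation, they hold on
some $U\in p$, both in $(\no,\cO)$ and in $M$. By
Fact~\ref{fact:convex}(2), we may take $U$ convex and quantifier-free,
and choose $a\in U\cap K$. Let $b$ list $a$, the constants and
parameters of $U$ and $\tau$, the tuple $\tau(a)$, and the inverses of
the arguments of the logarithms at $a$.

Let $P$ be a good relation. By Theorem~\ref{thm:local}, $P(\tau(t))$
vanishes near $y$. By Theorem~\ref{thm:identity}, it vanishes on $U$.
So all its derivatives at $a$ vanish. By Remark~\ref{rem:derivatives},
they are relations of $b$.

Let $D_0$ be given by coherence for $b$. Let $D_1(b')$ be the
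conjunction of $D_0(b')$ with the following universal conditions on the
corresponding data $U',\tau',a'$: the class $U'$ is convex and contains
$a'$; the conditions above hold on $U'$; the parameters of $\tau'$ are
regular; and the remaining coordinates of $b'$ are the indicated values
and inverses at $a'$. Then $M\models D_1(\varphi b)$.

If $b'$ satisfies $D_1$ in $(\no,\cO_0)$, all derivatives of
$P(\tau'(t))$ vanish at $a'$. By Remark~\ref{rem:derivatives} and
Theorem~\ref{thm:identity}, $P(\tau'(t))$ vanishes on $U'$. Since $D_1$
does not depend on $P$, we can take for $D(v)$ the formula
$\exists b'\,\exists t\,(D_1(b')\wedge t\in U'\wedge v=\tau'(t))$.
\end{proof}

\subsection{Transfer of inequalities}

Let $K\langle y\rangle$ be the $\cL$-substructure of $(\no,\cO)$
generated by $K$ and $y$.

\begin{prop}\label{prop:extend}
The field $K\langle y\rangle$ is closed. For each realization $u$ of
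$p$ in $M$, the map $\varphi$ extends to a coherent embedding of
$K\langle y\rangle$ sending $y$ to $u$.
\end{prop}

\begin{proof}
Let $V\subseteq K\langle y\rangle$ be the ring of values $F(y)$ of
members of good towers. Good towers can be concatenated. So by
Lemma~\ref{lem:transfer}, the rule $\varphi_u(F(y))=F(u)$ defines a
ring homomorphism $V\to M$. It commutes with $\exp$, and with $\log$
and series whenever the corresponding step is good. The ring $V$
contains the $\cL_0$-substructure generated by $K$ and $y$, and on this
substructure $\varphi_u$ is an $\cL_0$-embedding.

Let $k_1\subseteq k$ be the model of $\Tae$ generated by $K\cap k$,
together with $y$ if $y$ is residual. Call a truncation closed ring
$R$, with $K[y]\subseteq R\subseteq V$, \emph{faithful} if
$R\cap k=k_1$, $\log(R\cap\Nf)\subseteq R$, and
\[
r\prec1\ \Longrightarrow\ \varphi_u(r)\prec1
\qquad\text{for all $r\in R$ and all realizations $u$.}
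\]
Writing $r=c\n(1+\varepsilon)$, we see that $\varphi_u$ then preserves
the order and the predicate $\cO$ on $R$. So logarithms of positive
elements of $R$, and values of series at regular tuples from $R$, lie
in $V$ and are preserved by $\varphi_u$.

There is a faithful ring: take $K[k_1]$, $K[y]$ or
$K[\n_i^{\pm1}:i\geq1]$, according to the kind of $y$. Only the
truncation closedness of $K[y]$ needs comment. It holds because a
truncation of a product is a finite sum of products of segments of the
factors, as in the first paragraph of the proof of
Proposition~\ref{prop:split}. By Zorn's lemma there is a maximal
faithful ring $R$.

We first show that $e^\gamma\in R$ for purely infinite $\gamma\in R$.
An element of the ring generated by $R$ and these monomials is a finite
sum $\sum_ir_ie^{\gamma_i}$, with $r_i\in R\setminus\{0\}$ and the
$e^{\gamma_i}$ distinct modulo $R\cap\Nf$. The summands have disjoint
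supports. So this ring is truncation closed, has coefficients in $k_1$,
and contains the logarithms of its monomials. If the sum is $\prec1$,
and $\n_i$ is the leading monomial of $r_i$, then
$\log\n_i+\gamma_i<\cO$. These inequalities are preserved by
$\varphi_u$, so the image of the sum is $\prec1$. Thus the ring is
faithful, and it equals $R$.

Next, suppose that $R$ satisfies the hypothesis of
Proposition~\ref{prop:split} for some $n\geq-1$. Let $R^+$ be the
$R$-module generated by the values $S(b)$ of real series of heights at
most $n$ at regular tuples from $R$. It is a subring of $V$. By that
proposition it is truncation closed, with coefficients in $k_1$ and
monomials in $R$. If $r\in R^+$ and $r\prec1$, splitting at $1$ gives
\[
r=\sum_ir_iS_i(b_i),\qquad r_i\,m(b_i)\prec1\quad(m\in\supp S_i).
\]
The elements $r_i\,m(b_i)$ lie in $R$, so their images are $\prec1$. By
Remark~\ref{rem:dickson}(1), $\Sigma$ says that on regular tuples $S_i$
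is dominated by the maximum of finitely many of its monomials. Hence
$\varphi_u(r)\prec1$. So $R^+$ is faithful, and $R^+=R$.

For $n=-1$ this shows that $R$ is closed under restricted analytic
functions. The formulas
\[
\log(c\n(1+\varepsilon))=\log c+\log\n+\log(1+\varepsilon),\qquad
e^{\gamma+c+\varepsilon}=e^\gamma e^ce^\varepsilon
\]
then show that it is closed under $\log$ and $\exp$. In particular, it
is a field and satisfies the hypothesis for $n=0$. If $R$ is closed
under series of height $n$, then it satisfies the hypothesis for $n+1$,
by the definition of $\G_{n+1}$. By induction, $R$ is a closed field.

Therefore $R=V=K\langle y\rangle$, and $\varphi_u$ is an
$\cL$-embedding. All relations of the tuples $\tau(y)$ are now good, so
Lemma~\ref{lem:transfer} shows that $\varphi_u$ is coherent.
\end{proof}

\section{O-minimality}

\subsection{Quantifier elimination}

We need one gauge that leaves room for all types. Call $u,v>\R$
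equivalent if each is bounded by an iterated exponential of the other.
The equivalence classes are convex and have representatives $\kappa_s$,
increasing in $s\in\no$, with $\kappa_0=\omega$; see \cite{KM} and
\cite[\S5.3]{BM18}. The sign sequence $-+-+\cdots$, continued through
all the ordinals, divides $\no$ into a lower class with no cofinal
subset and an upper class with no coinitial subset. Let
\[
\cO^*=\{u:|u|<\kappa_s\text{ for some $s$ in the lower class}\}.
\]
This is a gauge with no cofinal subset, and $\no^{>\cO^*}$ has no
coinitial subset. By Fact~\ref{fact:convex}(3), $(\no,\cO^*)$ realizes
every $\cL_0$-type in one variable over each of its closed fields.

\begin{thm}\label{thm:qe}
The theory $\Sigma$ is complete and weakly o-minimal, and it has
quantifier elimination after adding a constant for an element $>\cO$.
If $M\models\Sigma$ and $A$ is a substructure not contained in $\cO$,
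then $A$ is elementary, and every $A$-definable subset of $M$ is
$\cL_0(A)$-definable.
\end{thm}

\begin{proof}
We use the gauge $\cO^*$. Let $\varphi_i:K\to M_i$ be coherent, for
$i=1,2$, and let $u_i\in M_i\setminus\varphi_iK$ have the same
$\cL_0$-type over $K$. Realize this type in $\no$. By
Proposition~\ref{prop:generator} and Corollary~\ref{cor:narrow}, it is
the type of $\sigma(y)$ for a generator $y$ and a change of variable
$\sigma$. By Proposition~\ref{prop:extend}, the $\varphi_i$ extend to
coherent embeddings of $K\langle y\rangle$ sending $\sigma(y)$ to
$u_i$. Their images are generated by $\varphi_iK$ and $u_i$.

It follows that, between sufficiently saturated models, the maps
$\varphi_2\varphi_1^{-1}$ form a back-and-forth system. So they are
elementary. By Lemma~\ref{lem:start} such maps exist, and therefore
$\Sigma$ is complete.

Now let $\iota$ be an embedding of $A$ into a model of $\Sigma$. Apply
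Lemma~\ref{lem:start} to some $x\in A^{>\cO}$ and to $\iota x$, and
then adjoin the elements of $A$ one at a time as above. We obtain a
closed field $K$ and an isomorphism $\varphi:K\to A$ such that both
$\varphi:K\to M$ and $\iota\varphi$ are coherent. So $\iota$ is a
partial elementary map. This proves quantifier elimination.

The first two paragraphs also show that the $\cL_0$-type of an element
over $A$ determines its $\cL$-type. By compactness, every
$\cL(A)$-formula in one variable is equivalent to an
$\cL_0(A)$-formula. Fact~\ref{fact:convex}(2) now gives weak
o-minimality, and with Tarski's test it shows that $A$ is elementary.
\end{proof}

\begin{cor}\label{cor:elementary}
For every gauge, $(\no,\cO)$ is a model of $\Sigma$ and all closed
fields are elementary substructures. In particular, $\T$ is an
elementary substructure of $(\no,\cO_0)$. The functions
$\no^{>\R}\to\no$ definable in $(\no,\cO_0)$ with real parameters are
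exactly the maps $x\mapsto f(x)$, for $f\in\T$.
\end{cor}

\begin{proof}
By Propositions~\ref{prop:generator} and~\ref{prop:extend}, any closed
field is obtained from $\T$ by adjoining generators transfinitely, and
so embeds into a sufficiently saturated model of $\Sigma$. By
Theorem~\ref{thm:qe}, the closed fields are models of $\Sigma$ and the
inclusions between them are elementary. Their directed union is $\no$.

If $F$ is definable with real parameters, then $f=F(\omega)$ lies in
$\T$. By Lemma~\ref{lem:start} and Theorem~\ref{thm:qe}, every $x>\R$
has the same type as $\omega$. Hence $F(x)=f(x)$.
\end{proof}

\subsection{Restricted functions}

\begin{thm}\label{thm:omin}
Expand the ordered exponential field $\no$ by the restrictions of all
real series to the classes $[-1,1]^p\times[a,+\infty)^s$, for all
$a>\R$. The resulting structure is o-minimal. The same holds for $\T$,
with $a\in\T^{>\R}$.
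\end{thm}

\begin{proof}
Let $X\subseteq\no$ be definable. Choose a field $K$, closed for
$\cO_0$, containing the parameters and the endpoints $a$ used in its
definition. These endpoints exceed the gauge $\cO_K$ of
Remark~\ref{rem:maximal}. So one and the same $\cL(K)$-formula defines
$X$ in $(\no,\cO_0)$ and in $(\no,\cO_K)$. Both are elementary
extensions of the same structure $K$, by
Corollary~\ref{cor:elementary}. By Theorem~\ref{thm:qe}, there is an
$\cL_0(K)$-formula $\theta$ defining $X$ in both.

Consider two distinct $\cL_0$-types over $K$ with the same cut. By
Fact~\ref{fact:convex}(3), they are the two types of $\lambda(v)$,
where $\lambda$ is definable over $K$ in $\Tae$ and $\R<v<K^{>\R}$.
Choose such a $v$ in $\no$. Then $v\in\cO_K\setminus\cO_0$. The number
$\lambda(v)$ therefore realizes one of the types in $(\no,\cO_K)$ and
the other in $(\no,\cO_0)$. Each type contains $\theta$ if and only if
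$\lambda(v)\in X$.

Thus the truth of $\theta$ depends only on the cut over $K$. By
compactness, $X$ is a finite union of points of $K$ and $K$-intervals.
The statement for $\T$ follows from Corollary~\ref{cor:elementary}.
\end{proof}

Every $f\in\T$ satisfies $f(x)=g(\log_dx)$ for a real series $g$ in one
variable and some $d$. So Theorem A follows.

\begin{cor}\label{cor:applications}\
\begin{enumerate}
\item Let $f\in\T$ and $\R<a<b$ in $\no$. There is $c\in(a,b)$ with
$f(b)-f(a)=(b-a)f'(c)$. If $a,b\in\T$, one can take $c\in\T$.
\item For each member of a tower, the number of convex components of
its class of zeros has a finite bound independent of the values of the
constants and parameters.
\end{enumerate}
\end{cor}

\begin{proof}
By Remark~\ref{rem:derivatives}, the function $x\mapsto f(x)$ has
derivative $x\mapsto f'(x)$. So (1) is the mean value theorem in the
o-minimal fields of Theorem~\ref{thm:omin}. Part (2) follows by
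compactness from the weak o-minimality of all models of $\Sigma$.
\end{proof}

\begin{thebibliography}{DMM01}

\bibitem[ADH17]{ADH17} M. Aschenbrenner, L. van den Dries and J. van der
Hoeven, \emph{Asymptotic differential algebra and model theory of
transseries}, Ann. of Math. Stud. 195, Princeton Univ. Press, 2017.

\bibitem[ADH19]{ADH19} M. Aschenbrenner, L. van den Dries and J. van der
Hoeven, \emph{The surreal numbers as a universal $H$-field}, J. Eur.
Math. Soc. 21 (2019), 1179--1199.

\bibitem[BaM25]{BaM} V. Bagayoko and V. Mantova, \emph{Taylor expansions
over generalised power series}, preprint, 2025.

\bibitem[BM18]{BM18} A. Berarducci and V. Mantova, \emph{Surreal
numbers, derivations and transseries}, J. Eur. Math. Soc. 20 (2018),
339--390.

\bibitem[BM19]{BM19} A. Berarducci and V. Mantova, \emph{Transseries as
germs of surreal functions}, Trans. Amer. Math. Soc. 371 (2019),
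3549--3592.

\bibitem[CL11]{CL} R. Cluckers and L. Lipshitz, \emph{Fields with
analytic structure}, J. Eur. Math. Soc. 13 (2011); arXiv:0908.2376.

\bibitem[CLR08]{CLR} R. Cluckers, L. Lipshitz and Z. Robinson,
\emph{Real closed fields with nonstandard and standard analytic
structure}, J. London Math. Soc. 78 (2008); arXiv:math/0610666.

\bibitem[Co76]{Co} J. H. Conway, \emph{On numbers and games}, Academic
Press, 1976.

\bibitem[CH20]{CH} P. Cubides Kovacsics and D. Haskell, \emph{Real
closed valued fields with analytic structure}, Proc. Edinb. Math. Soc.
63 (2020); arXiv:1812.02490.

\bibitem[DE01]{DE} L. van den Dries and P. Ehrlich, \emph{Fields of
surreal numbers and exponentiation}, Fund. Math. 167 (2001), 173--188;
erratum, 168 (2001), 295--297.

\bibitem[DL95]{DL} L. van den Dries and A. Lewenberg,
\emph{$T$-convexity and tame extensions}, J. Symbolic Logic 60 (1995),
74--102.

\bibitem[DMM94]{DMM94} L. van den Dries, A. Macintyre and D. Marker,
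\emph{The elementary theory of restricted analytic fields with
exponentiation}, Ann. of Math. 140 (1994), 183--205.

\bibitem[DMM97]{DMM97} L. van den Dries, A. Macintyre and D. Marker,
\emph{Logarithmic-exponential power series}, J. London Math. Soc. 56
(1997), 417--434.

\bibitem[DMM01]{DMM01} L. van den Dries, A. Macintyre and D. Marker,
\emph{Logarithmic-exponential series}, Ann. Pure Appl. Logic 111
(2001), 61--113.

\bibitem[DS98]{DS} L. van den Dries and P. Speissegger, \emph{The real
field with convergent generalized power series}, Trans. Amer. Math.
Soc. 350 (1998), 4377--4421.

\bibitem[\'Ec92]{Ec} J. \'Ecalle, \emph{Introduction aux fonctions
analysables et preuve constructive de la conjecture de Dulac}, Hermann,
1992.

\bibitem[Ed09]{Ed} G. A. Edgar, \emph{Transseries: composition,
recursion, and convergence}, preprint, 2009.

\bibitem[Fr24]{Fr} P. Freni, \emph{Truncations in languages of
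generalized power series and the structure of $T$-$\lambda$-spherical
completions of o-minimal fields}, arXiv:2407.07442.

\bibitem[KM15]{KM} S. Kuhlmann and M. Matusinski, \emph{The
exponential-logarithmic equivalence classes of surreal numbers}, Order
32 (2015), 53--68.

\bibitem[Ma26]{Ma} V. Mantova, \emph{Monotonicity and a Taylor
approximation theorem for transseries}, arXiv:2601.07747.

\bibitem[MR93]{MR} M.-H. Mourgues and J.-P. Ressayre, \emph{Every real
closed field has an integer part}, J. Symbolic Logic 58 (1993),
641--647.

\bibitem[Re93]{Re} J.-P. Ressayre, \emph{Integer parts of real closed
exponential fields}, in: Arithmetic, proof theory, and computational
complexity, Oxford Univ. Press, 1993, 278--288.

\end{thebibliography}

\end{document}
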